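\documentclass[oneside,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}{\mathcal}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\begin{document}
\title[The Fyodorov--Hiary--Keating law for partial sums]{The Fyodorov--Hiary--Keating law for partial sums of random multiplicative functions and of the Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a Steinhaus random multiplicative function $f$ we find the limiting distribution of the maximum of $|\sum_{n\leqs N}f(n)n^{-1/2-ih}|$ over $0\leqs h\leqs1$. On the logarithmic scale it is a Gumbel law shifted by critical multiplicative chaos, as Fyodorov, Hiary and Keating predict for the zeta function. We also find the limit of every power of the modulus above the second. We then show, unconditionally, that the same laws govern partial sums of the zeta function on the critical line at a random height in $[T,2T]$, for all lengths $N\to\infty$ with $N=T^{o(1)}$.
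\end{abstract}
\maketitle

\section{Introduction}

Let $f$ be a Steinhaus random multiplicative function, so that $f$ is completely multiplicative and its values at the primes are independent and uniform on the unit circle. For any completely multiplicative $g$ write
\[
M_g(h)=\sum_{n\leqs N}\frac{g(n)}{n^{1/2+ih}},\qquad a_N=\frac{\log N}{(\log\log N)^{3/4}}.
\]
If $g(n)=n^{-i\tau}$ with $\tau\in[T,2T]$, this is a partial sum of the zeta function, and for $N=T$ and bounded $h$ it equals $\zeta(\frac12+i\tau+ih)+o(1)$. Aymone, Heap and Zhao \cite{AHZ} proposed $M_f$ as a model for the extreme values of $\zeta$. By sampling independent copies of $M_f(0)$ they recovered the leading order of the conjectures of Farmer--Gonek--Hughes \cite{FGH} and Fyodorov--Hiary--Keating \cite{FHK,FK}.

The second of these conjectures goes far beyond the leading order. It asserts that, for $\tau$ uniform on $[T,2T]$,
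\begin{equation}\label{fhk}
\max_{0\leqs h\leqs1}\log|\zeta(\tfrac12+i\tau+ih)|-\log a_T
\end{equation}
converges in law to a randomly shifted Gumbel variable. Both the exponent $3/4$ and the random shift come from correlations in $h$, so independent copies cannot produce them. This leaves two questions. Does the model, with its true correlations, obey the full prediction? And can one prove that it describes the arithmetic sums it is meant to imitate?

The leading order of the maximum in \eqref{fhk} is due to Najnudel \cite{N} and Arguin--Belius--Bourgade--Radziwi\l\l--Soundararajan \cite{ABBRS}, and an upper bound to second order to Harper \cite{Hpart}. Arguin--Bourgade--Radziwi\l\l\ \cite{ABR1,ABR2} proved that \eqref{fhk} is tight. For the random Euler product the first two terms were found by Arguin--Belius--Harper \cite{ABH}. Convergence in law is known for branching random walks \cite{Ai}, Gaussian fields \cite{Ma} and random unitary matrices \cite{PZ}. On the arithmetic side, the closest result is a recent theorem of Ouimet \cite{O1}. It gives a Gumbel law, with no random shift, on intervals whose length is a positive power of $\log T$ and whose distance from the critical line is at least $(\log\log T)^{9/2}/\log T$.

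We work on the critical line and on an interval of length one. The limit is described by the critical chaos measure
\begin{equation}\label{mu}
\mu(dh)=\lim_{y\to\infty}\frac{\sqrt{\log\log y}}{\log y}\prod_{p\leqs y}\Big|1-\frac{f(p)}{p^{1/2+ih}}\Big|^{-2}dh\qquad(0\leqs h\leqs1).
\end{equation}
Saksman and Webb \cite[Theorem 1.9]{SW} showed that this limit exists in law, is non-trivial, and has $\EE\mu([0,1])^s<\infty$ for $0<s<1$. For convergence in probability see Gorodetsky--Wong \cite{GW}.

\begin{thm}\label{max thm}
There is a constant $C\in(0,\infty)$ such that, for disjoint intervals $I_1,\dots,I_k\subset[0,1]$ of positive length and real $V_1,\dots,V_k$,
\[
\lim_{N\to\infty}\PP\Big(\sup_{h\in I_j}|M_f(h)|\leqs e^{V_j}a_N\text{ for all }j\Big)=\EE\exp\Big(-C\sum_{j\leqs k}e^{-2V_j}\mu(I_j)\Big).
\]
\end{thm}

Thus $\max\log|M_f|-\log a_N$ converges in law to $\frac12(\mathsf G+\log(C\mu([0,1])))$, where $\mathsf G$ is an independent standard Gumbel variable. The probability that the maximum is attained in an interval $I$ tends to $\EE[\mu(I)/\mu([0,1])]$.

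We deduce Theorem \ref{max thm} from a precise form of the freezing transition of \cite{FK}.

\begin{thm}\label{freezing thm}
For each $\beta>2$ there is a constant $C_\beta\in(0,\infty)$ such that, for all continuous $\phi\geqs0$,
\begin{equation}\label{laplace}
\lim_{N\to\infty}\EE\exp\Big(-\log N\int_0^1\phi(h)\Big|\frac{M_f(h)}{a_N}\Big|^\beta dh\Big)=\EE\exp\Big(-C_\beta\int_0^1\phi^{2/\beta}d\mu\Big).
\end{equation}
\end{thm}

Given $\mu$, the limiting measure is purely atomic and stable of index $2/\beta$. In particular the Gibbs measure $|M_f|^\beta dh/\int_0^1|M_f|^\beta$ converges in law to an atomic measure with Poisson--Dirichlet weights of parameter $2/\beta$. Related results appear in \cite{AT} for a random sum over primes, and in \cite{O2} for $\zeta$ on long intervals off the critical line.

We turn to the second question. Let $g=g_N$ be a random completely multiplicative function with $|g(p)|=1$ for $p\leqs N$. Call it \emph{admissible} if, for every fixed $A$ and all large $N$,
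\begin{equation}\label{admissible}
\big|\EE[g(m)\overline{g(n)}]\big|\leqs N^{-A}\qquad\text{for distinct }m,n\leqs N^A.
\end{equation}
Here $N$ may tend to infinity along any sequence. The number of moments supplied by \eqref{admissible} may grow arbitrarily slowly, whilst the maximum is taken over about $\log N$ points. Nevertheless the condition determines the extreme values.

\begin{thm}\label{coupling thm}
Let $g$ be admissible and $\beta>2$. Then $g$ and $f$ can be coupled so that $\Delta=\big||M_g|-|M_f|\big|/a_N$ satisfies
\[
\sup_{0\leqs h\leqs1}\Delta(h)+\log N\int_0^1\Delta(h)^\beta dh\to0
\]
in probability. Hence Theorems \ref{max thm} and \ref{freezing thm} hold for $M_g$, with the same constants.
\end{thm}

\begin{cor}\label{zeta cor}
Let $\tau$ be uniform on $[T,2T]$, and let $N\to\infty$ with $\log N=o(\log T)$. Then for all real $V$,
\[
\PP\bigg(\max_{0\leqs h\leqs1}\Big|\sum_{n\leqs N}\frac1{n^{1/2+i\tau+ih}}\Big|\leqs\frac{e^V\log N}{(\log\log N)^{3/4}}\bigg)\to\EE\exp\big(-Ce^{-2V}\mu([0,1])\big),
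\]
and these sums also satisfy \eqref{laplace}. The same holds for $\sum_{n\leqs N}\chi(n)n^{-1/2-ih}$, where $\chi$ is a uniformly chosen character modulo a prime $q$ and $\log N=o(\log q)$.
\end{cor}

\begin{rem}
The conjecture \eqref{fhk} is the case $N=T$, and we do not prove it. At that length the short range statistics of the zeros should affect the constant $C$. Our constants are obtained as limits, and we have no closed form for them.
\end{rem}

For Theorem \ref{freezing thm} we show that, near its peaks, $M_f$ is the Euler product over $p\leqs N^{1/K}$ times an independent sum over integers with no such prime factor, up to an error which vanishes as $K\to\infty$. This reduces matters to a Gaussian field with an independent microscopic weight. Freezing for Gaussian fields is due to Madaule--Rhodes--Vargas \cite{MRV}, and such weights were treated by Bertacco--Hairer \cite{BH}. We include a proof of the version we need (Proposition \ref{gaussian prop}) but claim no novelty for its statement.

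For Theorem \ref{coupling thm} we search for the peaks with an algorithm. It reads the primes one block at a time and discards the parts of $[0,1]$ that have fallen behind. The larger the primes, the fewer moments are available, but the fewer places remain to be examined. We show that the whole record of the search has nearly the same law for $g$ as for $f$. The division of the primes goes back to Harper \cite{Hmom} and is central to \cite{ABR1}. Polynomial substitutes for conditioning on prime sums appear in \cite{ABR1,Htyp}.

Throughout, $L=\log N$ and $p$ denotes a prime.

\section{Proof of Corollary \ref{zeta cor}}

By Theorem \ref{coupling thm} we need only check \eqref{admissible}. For distinct $m,n\leqs N^A$ we have $|\EE(m/n)^{-i\tau}|\ll N^A/T$, which suffices as $\log N=o(\log T)$. For characters the expectation vanishes once $N^A<q$. \qed

We record the form in which admissibility will be used. A \emph{polynomial of length $X$} is a function $Q(g)=\sum_{m,n\leqs X}c_{m,n}g(m)\overline{g(n)}$ on the torus of values $(g(p))_{p\leqs N}$. It is a polynomial \emph{in} a set of primes if only those primes occur. If $Q\geqs0$, then each of its at most $X^2$ Fourier coefficients is bounded by $\EE Q(f)$. So for admissible $g$, fixed $A$ and large $N$,
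\begin{equation}\label{domination}
\EE Q(g)\leqs(1+1/N)\,\EE Q(f)\qquad\text{for all }Q\geqs0\text{ of length }N^A.
\end{equation}

\section{Moment bounds}\label{moment sec}

For $3/2\leqs y<z\leqs N$ put $K_y=L/\log y$ and
\[
F_y(h)=\prod_{p\leqs y}\Big(1-\frac{g(p)}{p^{1/2+ih}}\Big)^{-1},\qquad
R_y(h)=\sum_{\substack{r\leqs N\\p\mid r\Rightarrow p>y}}\frac{g(r)}{r^{1/2+ih}},
\]
\[
P_{y,z}(h)=\sum_{y<p\leqs z}\ \sum_{p^k\leqs z^4}\frac{g(p)^k}{kp^{k(1/2+ih)}},\qquad E_{y,z}=e_\ell(P_{y,z}),
\]
where $e_\ell(w)=\sum_{k\leqs\ell}w^k/k!$ and $\ell=\lceil K_z^{1/2}\rceil$. Note that $R_{3/2}=M_g$ and $\log(F_z/F_y)=P_{y,z}+O(1/z)$. Until Section \ref{coupling sec}, probabilities and expectations refer to $g=f$, in which case all these processes are stationary.

We use the inequality (see \cite[Section 5]{AHZ})
\begin{equation}\label{hyper}
\EE\Big|\sum_n\frac{c_nf(n)}{\sqrt n}\Big|^{2k}\leqs\Big(\sum_n\frac{|c_n|^2\tau_k(n)}n\Big)^k,\qquad k\in\mathbb N.
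\end{equation}
Together with Mertens' theorem and Khintchine's inequality it gives
\begin{equation}\label{basic}
\EE|R_y|^2\asymp K_y,\qquad\EE|R_y|^4\ll K_y^4,\qquad(\EE|P_{y,z}|^k)^{1/k}\ll\sqrt k\log(2K_y).
\end{equation}
If $D$ is a Dirichlet polynomial of length $e^\Omega$, then $D$ is its own convolution with a Schwartz function at scale $1/\Omega$. Hence for $k\geqs1$,
\begin{equation}\label{sup}
\sup_{|h-h_0|\leqs1/\Omega}\big(|D(h)|+|D'(h)|/\Omega\big)^k\ll_k\int_\RR\frac{|D(h_0+u/\Omega)|^k}{(1+|u|)^{10}}du.
\end{equation}
Finally, the upper bound sieve gives, for $1\leqs U<V$,
\begin{equation}\label{sieve}
\sum_{\substack{U<r\leqs V\\p\mid r\Rightarrow p>z}}\frac1r\ll\frac{1+\log(V/U)}{\log z}.
\end{equation}

Fix $0<\theta\leqs10^{-3}$ and put $\beta_0=2+2\theta$. Implied constants may depend on $\theta$. Call a positive measure $\nu$ on the torus \emph{dominated above $y$} if $\int Q\,d\nu\leqs\EE Q(f)$ for every polynomial $Q\geqs0$ of length $N^{10}$ in the primes $p>y$.

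\begin{lem}\label{split lem}
Suppose $z\geqs L$, $K_z\geqs K_y^{2\theta}$, and $K_z$ is sufficiently large. Put
\[
D_1=R_y-(F_z/F_y)R_z,\qquad D_2=R_y-E_{y,z}R_z.
\]
If $I$ is an interval of length at most $1/L$ and $\nu$ is dominated above $y$, then
\[
\EE\sup_I|D_1|^{\beta_0}+\int\sup_I|D_2|^{\beta_0}d\nu\ll K_y^{1+3\theta}K_z^{\theta-1}.
\]
\end{lem}

\begin{proof}
We claim that each of $D=D_1,\ D_1'/L,\ D_2$ satisfies
\begin{equation}\label{two four}
\EE|D|^2\ll K_y/K_z,\qquad\EE|D|^4\ll K_y^4.
\end{equation}
In all three cases the coefficients $c_n$ are supported on integers composed of primes in $(y,N]$, and $|c_n|^2\ll n^{1/L}$. So the second bound follows from \eqref{hyper}.

Let $m$ run over integers composed of primes in $(y,z]$. The terms of $D_1$ are the $n=mr$ with $N/m<r\leqs N$ and $r$ free of primes up to $z$. By \eqref{sieve},
\[
\EE|D_1|^2+\EE|D_1'/L|^2\ll\sum_m\frac{1+\log m}{m\log z}\Big(1+\frac{\log m}L\Big)^2\ll\sum_m\frac{m^{1/\log z}}m\ll\frac{K_y}{K_z}.
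\]
The $m$th coefficient of $E_{y,z}$ lies in $[0,1]$. It equals $1$ unless $m$ has more than $\ell$ prime factors, counted with multiplicity, or is divisible by a prime power above $z^4$. Rankin's trick gives
\[
\EE|F_z/F_y-E_{y,z}|^2\ll(2/3)^\ell K_y^{3/2}+K_yz^{-3}\ll1/K_y.
\]
Since $R_z$ is independent of this difference, $\EE|D_1-D_2|^2\ll1$, which proves \eqref{two four}.

As $D_2$ has length $N^2$, its bounds also hold under $\nu$. Now apply H\"older's inequality with $\beta_0=2(1-\theta)+4\theta$. To insert the suprema, use \eqref{sup} for $D_2$ and $\sup_I|D_1|^{\beta_0}\ll L\int_I(|D_1|^{\beta_0}+|D_1'/L|^{\beta_0})$, where we may assume $|I|=1/L$.
\end{proof}

Interpolating in \eqref{basic} gives $\EE|R_y|^{\beta_0}\ll K_y^{1+3\theta}$. In Section \ref{coupling sec} we need the correct coefficient of $\theta$, which we obtain by the device of Heap--Radziwi\l\l--Soundararajan \cite{HRS}.

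\begin{lem}\label{fractional lem}
If $y\geqs L$, $K_y$ is sufficiently large, and $I,\nu$ are as in Lemma \ref{split lem}, then
\[
\int\sup_I|R_y|^{\beta_0}d\nu\ll K_y^{1+2\theta+3\theta^2}.
\]
\end{lem}

\begin{proof}
By \eqref{sup} we may work at a fixed point $h$. Define $z$ by $K_z=K_y^{2\theta}$. By Lemma \ref{split lem} it suffices to treat $E_{y,z}R_z$. For every complex $w$,
\[
|e_\ell(w)|^{\beta_0}\ll|e_\ell((1+\theta)w)|^2+(12|w|/\ell)^{4\ell}.
\]
Indeed, if $|w|\leqs\ell/10$ then both truncated exponentials are within a factor $2$ of the full ones in modulus. Otherwise $|e_\ell(w)|\leqs(12|w|/\ell)^\ell$. Let $Q$ be the right hand side at $w=P_{y,z}$. This is a polynomial of length $N$ in the primes of $(y,z]$. Its second term has mean at most $1$ by \eqref{basic}. Comparing coefficients, its first term has mean at most $\EE|F_z/F_y|^{\beta_0}\ll(K_y/K_z)^{(1+\theta)^2}$. Therefore
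\[
\int Q|R_z|^{\beta_0}d\nu\leqs\Big(\int Q|R_z|^2d\nu\Big)^{1-\theta}\Big(\int Q|R_z|^4d\nu\Big)^\theta\ll\Big(\frac{K_y}{K_z}\Big)^{(1+\theta)^2}K_z^{1+3\theta},
\]
and this is acceptable.
\end{proof}

\begin{lem}\label{poly lem}
Let $K\geqs2$ and $m$ be fixed integers with $K\mid m$, and put $y=N^{1/K}$. Let $\mathbf S(h)$ be the vector of sums
\[
S_j(h)=\sum_{N^{(j-1)/m}<p\leqs N^{j/m}}g(p)p^{-1/2-ih},\qquad m/K<j\leqs m.
\]
There is a polynomial $Q_m$, independent of $N$, such that $R_y-Q_m(\mathbf S)$ is a Dirichlet polynomial of length $N$ and, for all $k>0$,
\[
\lim_{m\to\infty}\limsup_{N\to\infty}\EE|R_y-Q_m(\mathbf S)|^k=0.
\]
\end{lem}

\begin{proof}
Take $Q_m(\mathbf S)=\sum\prod_jS_j^{k_j}/k_j!$, summed over $\sum_j jk_j\leqs m$. Its coefficients lie in $[0,1]$ and are supported on the integers $r$ occurring in $R_y$. They equal $1$ when $r$ is squarefree and $r\leqs N^{1-K/m}$, since $r$ has at most $K$ prime factors. By \eqref{sieve} the second moment of the difference is $\ll K^2/m+o(1)$. By \eqref{hyper} every higher moment is bounded uniformly in $m$, so H\"older's inequality completes the proof.
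\end{proof}

\section{The Gaussian model}

\subsection{Construction}

Fix a smooth function $\varkappa$, supported in $[-1,1]$, with $\varkappa(0)=1$ and $\varkappa(x)=\int_0^\infty\cos(xu)\psi(u)du$ for some $\psi\geqs0$. Let $\xi$ be a standard complex white noise on $(0,\infty)\times\RR$. For a region $S$ put
\[
G(S)(h)=\int_Se^{-ihu}\sqrt{e^{-s}\psi(e^{-s}u)}\,\xi(du,ds),
\]
and define the smooth stationary fields
\[
X_t=\Re G(\{0<s\leqs t\}),\qquad X_t^\sharp=\Re G(\{1\leqs u\leqs e^t\}).
\]
Since $\int_\RR e^{-s}\psi(e^{-s}u)ds=1/u$, we have $G(\{1\leqs u\leqs U\})=\int_1^Uu^{-1/2}e^{-ihu}dB_u$ for a complex Brownian motion $B$. The covariance of $X_t$ is $\frac12\int_0^t\varkappa(e^s(h-h'))ds$, so $X_t-X_s$ has range of dependence $e^{-s}$. Duplantier, Rhodes, Sheffield and Vargas \cite{DRSV1,DRSV2} proved that
\begin{equation}\label{drsv}
(t-X_t)e^{2X_t-t}dh\to\mu',\qquad\sqrt t\,e^{2X_t-t}dh\to c_0\mu'
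\end{equation}
vaguely in probability, where $c_0>0$ and $\mu'$ almost surely has full support and no atoms.

Let $\mc G_t$ be generated by $\xi$ on $\{s\leqs t\}$ and one auxiliary independent uniform variable. The following coupling is essentially that of \cite{SW}.

\begin{lem}\label{sw lem}
One can realise $f$ as a $\mc G_\infty$-measurable function so that
\[
\sum_{p\leqs y}f(p)p^{-1/2-ih}-G(\{1\leqs u\leqs\log y\})(h)\quad\text{and}\quad\log|F_y(h)|-X^\sharp_{\log\log y}(h)
\]
almost surely converge uniformly on $[0,1]$ as $y\to\infty$.
\end{lem}

\begin{proof}
Let $u_m=m^{1/3}$, and let the $m$th block consist of the primes with $u_m<\log p\leqs u_{m+1}$. Over this block $\sum1/p=\log(u_{m+1}/u_m)+O(m^{-20})$ by the prime number theorem, and $\sum p^{-3/2}\ll m^{-20}$. By the central limit theorem in Yurinskii's coupling form \cite{Y}, we can arrange that $\sum f(p)/\sqrt p$ and $\int_{u_m}^{u_{m+1}}u^{-1/2}dB_u$ differ by $O(m^{-2})$ with probability $1-O(m^{-2})$, independently for each $m$. These differences are almost surely summable. The maximal partial sums within a block have fourth moment $O(m^{-2})$, so they tend to zero almost surely.

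This proves the first claim with the phases $p^{-ih}$ and $e^{-ihu}$ replaced by $e^{-ihu_m}$. The replacement changes each phase by $O(1/u_m)$ in the Sobolev space $H^1[0,1]$. As $\sum1/(p\log^2p)$ and $\int_1^\infty u^{-3}du$ converge, the errors are $L^2$-bounded martingales in $H^1[0,1]$, and so converge uniformly. The same argument handles the prime squares in $\log F_y$, and the higher powers converge absolutely.
\end{proof}

\subsection{Tail bounds}

Let $S_i$ be a random walk with independent centred Gaussian steps whose variances lie in $[\frac12,\frac32]$. For $z\geqs1$ the probability that $S_i\leqs z+\log i$ for all $i\leqs n$ is $O(z/\sqrt n)$; see \cite[Probability Result 1]{Hlow}. Suppose $b_i\leqs z$ and $b_{n-i}\leqs b_n+\log(1+3i)$ for all $i$. Then for $x\geqs0$,
\begin{equation}\label{ballot}
\PP\big(S_i\leqs b_i\text{ for }i\leqs n,\ b_n-S_n\in[x,x+1]\big)\ll z(1+x)n^{-3/2}.
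\end{equation}
To see this, apply the quoted bound to the first third of the steps and to the last third reversed, and use the Gaussian density for the middle third. If we condition on any one step $\eta$, the same argument gives \eqref{ballot} with an extra factor $1+|\eta|$.

For $t\geqs10$ let $\mathbb T$ consist of the integers in $[1,t/2-1]$ and the points of $t-\mathbb Z$ in $[t/2,t]$. Its gaps lie between $1$ and $3$. For $A\geqs1$ put
\[
b_s=A+\min\big(0,\log(1+t-s)-\tfrac34\log t\big),\qquad W_s=X_s-s.
\]
Let $\widetilde\EE$ denote expectation weighted by $e^{2X_t(h)-t}$. Under this measure $s\mapsto W_s(h)$ is a Brownian motion with variance $s/2$ and no drift.

\begin{lem}\label{tail lem}
Let $\beta>2$ and $V_s=\int_0^1e^{\beta W_s}(e^s+\beta|X_s'|)dh$. Then
\[
\PP\big(V_s>e^{\beta b_s}\text{ for some }s\in\mathbb T\big)\ll_\beta Ae^{-2A}.
\]
The same holds with $X^\sharp$ in place of $X$.
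\end{lem}

\begin{proof}
We have $\sup_{[0,1]}e^{\beta W_s}\leqs V_s$. So if $s$ is the first time at which the bound fails, then $W_r(h)\leqs b_r$ for all $h$ and all earlier $r\in\mathbb T$. For either field, $X_s'(h)$ is independent of the path $(X_r(h))_r$, and $\EE|X_s'(h)|\ll e^s$. By Markov's inequality, the probability of a first failure at $s$ is
\[
\ll e^{-2b_s}\,\widetilde\EE\big[e^{-(\beta-2)(b_s-W_s)};\ W_r\leqs b_r\text{ for }r<s\big]\ll Ae^{-2b_s}s^{-3/2}.
\]
Here we integrated out the last step and used \eqref{ballot}. Finally, $e^{-2b_s}\leqs e^{-2A}(1+t^{3/2}(1+t-s)^{-2})$, and we sum over $s$.
\end{proof}

\subsection{Freezing with a weight}

Let $Y\geqs0$ be a continuous stationary process with finite mean and finite range of dependence. For each $t$ let $Y_t$ be independent of $\mc G_t$ and distributed as $Y(e^t\,\cdot)$. For $\beta>2$ put
\[
Z_t(dh)=t^{3\beta/4}e^{t+\beta W_t(h)}Y_t(h)\,dh.
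\]

\begin{prop}\label{gaussian prop}
There is a constant $C(Y)\geqs0$, positive if $Y\equiv1$, such that
\[
\EE e^{-Z_t(\phi)}\to\EE\exp\Big(-C(Y)\int\phi^{2/\beta}d\mu'\Big)
\]
for every $\mc G_\infty$-measurable continuous $\phi\geqs0$ on $[0,1]$. Moreover, $\sqrt t\,e^{2X_t-t}Y_t\,dh\to c_0\EE[Y(0)]\mu'$ in probability.
\end{prop}

\begin{proof}
For the last claim we may truncate $Y$. The variance given $\mc G_t$ is then bounded by a constant times the total mass of $\sqrt t\,e^{2X_t-t}dh$ times its largest mass on an interval of length $O(e^{-t})$. This tends to zero by \eqref{drsv}, as $\mu'$ has no atoms.

For the main claim we use size biasing, as in the Chen--Stein method. First let $\phi$ be deterministic, continuous on $\RR$ and supported in a bounded interval $J$. By Lemma \ref{tail lem} and Jensen's inequality,
\begin{equation}\label{root}
\EE Z_t(J)^{1/\beta}\ll1
\end{equation}
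uniformly in $t\geqs0$, even with $(1+t)^{3\beta/4}$ in the definition of $Z_t$. Fix large integers $A,r$ and $\ell<m$, and let $t\to\infty$. Constants in Steps 1--3 may depend on $A$.

\smallskip\noindent\emph{Step 1: the biased measure.}
Let $\mc B(h)$ be the event that $W_s(h)\leqs b_s$ for all $s\in\mathbb T$. It holds throughout $J$ with probability $1-O(Ae^{-2A})$. Write
\[
x_s=-W_s(h)-\tfrac34\log t,\qquad d_s=b_s-W_s(h),\qquad s_*=\min(s,1+t-s),
\]
and define a finite measure $\widehat\PP$ by
\[
\widehat\EE[H]=\EE\int_JH\,\mathbf 1_{\mc B(h)}Z_t(dh)=t^{3/2}\int_J\widetilde\EE\big[He^{-(\beta-2)x_t}Y_t(h);\mc B(h)\big]dh.
\]
For $j\in\mathbb T$ with predecessor $j^-$ (and $1^-=0$), let $\Lambda_j$ be the supremum of $e^{-j}|X_j'-X_{j^-}'|$ within distance $e^{3-j}$ of $h$. Under $\widetilde\EE$ the layers $X_j-X_{j^-}$ are independent and $\Lambda_j$ has uniformly Gaussian tails. Condition on the $j$th layer and apply \eqref{ballot} on $[0,s]$ and on $[s,t]$. This shows that $\widehat\EE e^{50\Lambda_j}\ll1$ and
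\begin{equation}\label{repulsion}
\widehat\EE\big[e^{50\Lambda_j};\ d_s\in[x,x+1]\big]\ll(1+x)^2s_*^{-3/2}\qquad(j,s\in\mathbb T).
\end{equation}
We also have
\begin{equation}\label{osc}
|X_s(h')-X_s(h)|\leqs|h'-h|\sum_{j\leqs s}e^j\Lambda_j\qquad(|h'-h|\leqs e^{3-s}).
\end{equation}

\smallskip\noindent\emph{Step 2: intermediate distances.}
Put
\[
\sigma_s=\Big(\frac t{1+t-s}\Big)^{3/4}\sup_{|h'-h|\leqs e^{3-s}}e^{W_s(h')}.
\]
By \eqref{osc} and convexity, $\sigma_s\ll s_*^{1/4}e^{-d_s}\sum_{j\leqs s}e^{j-s}e^{50\Lambda_j}$. Hence \eqref{repulsion} gives
\begin{equation}\label{sigma}
\widehat\EE\sigma_s\ll s_*^{-5/4}.
\end{equation}
The $Z_t$-mass of the annulus $e^{-s}\leqs|h'-h|\leqs e^{3-s}$ is at most $\sigma_s^\beta$ times a variable to which \eqref{root} applies at time $t-s$. For $s\leqs t-\ell$ this variable is independent of $\mc G_s$, the path at $h$ and $Y_t(h)$. Call $h'$ \emph{near} if $|h'-h|\leqs e^{\ell-t}$, \emph{far} if $|h'-h|>e^{3-r}$, and \emph{intermediate} otherwise. Summing over $r\leqs s\leqs t-\ell$ gives
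\begin{equation}\label{mid}
\widehat\EE\min\big(1,Z_t(\text{intermediate})\big)\ll r^{-1/4}+\ell^{-1/4}.
\end{equation}

\smallskip\noindent\emph{Step 3: the first moment.}
Let $\mc E(h)$ be the part of $\mc B(h)$ on which $W_s(h)\leqs0$ for all real $s\in[r,t/2]$ and $x_s\geqs0$ for all real $s\in[t/2,t-\ell]$. By \eqref{repulsion}, we have $d_s\geqs s_*^{1/10}$ throughout $\mathbb T\cap[r,t-\ell]$ outside a set of $\widehat\PP$-measure $O(r^{-1/5}+\ell^{-1/5})$. The Brownian bridge starting at $s\in\mathbb T$ then violates the new conditions with probability $O(\exp(-cs_*^{1/5}))$. Therefore
\begin{equation}\label{flat}
\widehat\PP(\mc E(h)\text{ fails})\ll r^{-1/5}+\ell^{-1/5}.
\end{equation}

Next,
\[
Z_t(\text{near})=e^{-\beta x_t}\int_{|u|\leqs e^\ell}e^{\beta(X_t(h+ue^{-t})-X_t(h))}Y_t(h+ue^{-t})\,du.
\]
Let $Z^*$ be this expression with $X_t-X_{t-m}$ in place of $X_t$ inside the integral. By \eqref{osc},
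\begin{equation}\label{memory}
\widehat\EE\sup_{v\geqs0}\big|e^{-vZ_t(\text{near})}-e^{-vZ^*}\big|\ll e^{\ell-m}.
\end{equation}
Brownian motion killed at zero has transition density
\[
\rho_u(a,b)=(\pi u)^{-1/2}\big(e^{-(a-b)^2/u}-e^{-(a+b)^2/u}\big).
\]
Given $W_r(h)=-z<0$, the density under $\widetilde\EE$ of $x_{t-m}$ at $x>0$, on the event that the new conditions hold up to time $t-m$, is
\[
\int_0^\infty\rho_{t/2-r}(z,v+\tfrac34\log t)\,\rho_{t/2-m}(v,x)\,dv\sim\frac{4zx}{\sqrt\pi\,t^{3/2}}.
\]
It is also $O(zxt^{-3/2})$ uniformly. Given $x_{t-m}$, the joint law of $x_t$, $Y_t(h)$, $Z^*$ and the remaining conditions in $\mc E(h)$ does not depend on $t$ or $h$. By dominated convergence,
\begin{equation}\label{first}
\EE\Big[\frac{dZ_t}{dh}\mathbf 1_{\mc E(h)}e^{-vZ^*}\,\Big|\,\mc G_r\Big]\to\gamma(v)D_r(h)\quad\text{in }L^1.
\end{equation}
Here $\gamma=\gamma_{A,\ell,m}\geqs0$ is deterministic, bounded and non-increasing, and
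\[
D_r=(r-X_r)_+e^{2X_r-r}\,\mathbf 1(W_s\leqs A\text{ for }s=1,\dots,r).
\]

\smallskip\noindent\emph{Step 4: the Laplace transform.}
For $0\leqs\lambda\leqs1$ let $\Psi(\lambda)=\EE[e^{-\lambda Z_t(\phi)}\mid\mc G_r]$, so that
\[
-\Psi'(\lambda)=\EE\Big[\int\phi(h)e^{-\lambda Z_t(\phi)}Z_t(dh)\,\Big|\,\mc G_r\Big].
\]
We measure errors in $L^1(d\lambda\times\PP)$. Inserting $\mathbf 1_{\mc E(h)}$ costs at most $\EE\min(1,Z_t(\phi\mathbf 1_{\mc E^c}))$, which is controlled by \eqref{flat}. In the exponent we drop the intermediate points by \eqref{mid}, and replace the near points by $\phi(h)Z^*$ by \eqref{memory} and uniform continuity. Given $\mc G_r$, the factor from the far points is independent of the rest. Its conditional mean is $\Psi(\lambda)+O(\sigma_r)$ by \eqref{root}, and \eqref{sigma} controls this error. So \eqref{first} gives
\[
-\Psi'(\lambda)=\Psi(\lambda)\int\phi\,\gamma(\lambda\phi)D_r\,dh+\text{error}.
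\]
Solving this equation, with $\Gamma(v)=\int_0^v\gamma$, we obtain
\[
\limsup_{t\to\infty}\EE\Big|\Psi(1)-e^{-\int\Gamma(\phi)D_r\,dh}\Big|\ll_\phi Ae^{-2A}+C_A\big(r^{-1/5}+\ell^{-1/5}+e^{\ell-m}\big).
\]
Let $r\to\infty$. By \eqref{drsv} and Lemma \ref{tail lem}, $D_r\,dh\to\mu'$ on $J$ outside an event of probability $O(Ae^{-2A})$. Now take a sequence of triples $(A,\ell,m)$ along which the remaining error tends to zero. The functions $\Gamma$ are increasing and concave, and they are locally bounded because $Z_t$ is tight. So a subsequence converges pointwise, and we again call the limit $\Gamma$. Then
\begin{equation}\label{stable}
\EE\big[He^{-Z_t(\phi)}\big]\to\EE\Big[H\exp\Big(-\int\Gamma(\phi)d\mu'\Big)\Big]
\end{equation}
for every bounded $H$ which is measurable with respect to some $\mc G_s$, and hence for every bounded $\mc G_\infty$-measurable $H$.

\smallskip\noindent\emph{Step 5: conclusion.}
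Add a constant $b$ to all the fields $X_s$. The argument above is unaffected, and so are the functions $\gamma_{A,\ell,m}$. But $Z_t$ is multiplied by $e^{\beta b}$ and $\mu'$ by $e^{2b}$. Letting $\phi$ decrease to the indicator of an interval in \eqref{stable}, we find $\Gamma(e^{\beta b})=e^{2b}\Gamma(1)$. Thus $\Gamma(v)=C(Y)v^{2/\beta}$. Since $\mu'$ has no atoms we may restrict to $[0,1]$. A random $\phi$ is approximated uniformly, in probability, by ones taking finitely many values, and these are covered by \eqref{stable}.

If $Y\equiv1$, then \eqref{first} with $v=0$ shows that $\widehat\PP$ has mass $\gg1$. Step 2, summed over all $s\in\mathbb T$, gives $\widehat\EE Z_t(J)^{1/\beta}\ll1$ for $J=[0,1]$. So $\EE[Z_t(J)e^{-Z_t(J)}]\geqs\widehat\EE e^{-Z_t(J)}\gg1$, and $C(1)>0$.
\end{proof}

\section{Freezing: Proof of Theorem \ref{freezing thm}}

Say that a family of random measures on $[0,1]$ \emph{freezes} if its Laplace functional converges to the right hand side of \eqref{laplace} for some constant $C_\beta\geqs0$. These limit laws form a closed set. So a family freezes if, for each $\epsilon>0$, it is eventually within $\epsilon$ in total variation of a freezing family with probability at least $1-\epsilon$.

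We use two consequences of Fubini's theorem. Let $\nu$ be a random measure of total mass $U$, and let $(Y,\widetilde Y)$ be a non-negative stationary process independent of $\nu$. Then
\begin{equation}\label{swap}
\EE\Big[\int|Y-\widetilde Y|\,d\nu\,\Big|\,\nu\Big]=U\,\EE|Y(0)-\widetilde Y(0)|,
\end{equation}
\begin{equation}\label{lower}
\EE\min\Big(1,\int Yd\nu\Big)\geqs\EE\min(1,Y(0))\cdot\EE\frac U{1+U}.
\end{equation}

\subsection{The factorised sum}

\begin{lem}\label{product lem}
Fix $\beta>2$ and an integer $K\geqs2$, and let $y=N^{1/K}$. Then $L|F_yR_y/a_N|^\beta dh$ freezes, with constant $C_{\beta,K}$ say. Also $(\log y)|F_y/a_y|^\beta dh$ freezes with a positive constant.
\end{lem}

\begin{proof}
Put $t=\log\log y$ and note that $a_N\sim Ka_y$. The second family is tight by Lemmas \ref{sw lem} and \ref{tail lem}. By Lemma \ref{poly lem} and \eqref{swap} we may replace $|R_y|^\beta$ by $|Q_m(\mathbf S)|^\beta$. Since $\mathbf S$ has bounded moments, we may replace this by $\Theta(\mathbf S)$ with $\Theta\geqs0$ bounded and Lipschitz. By Lemma \ref{sw lem} we may then replace $\log|F_y|$ by $X_t^\sharp+\Phi_1$, where $\Phi_1$ is continuous and $\mc G_\infty$-measurable, and each $S_j$ by $G(U_j)$, where $U_j=\{(j-1)L/m<u\leqs jL/m\}$.

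Fix a large $n$, put $t'=t-n$, and define
\begin{gather*}
H=\Re G(\{u>e^t,\ s\leqs t'\}),\qquad H_0=G(\{u\leqs e^t,\ s>t'\}),\\
H_j=G(U_j\cap\{s>t'\}).
\end{gather*}
The variances of $H$ and $G(U_j)-H_j$ do not depend on $t$, and tend to zero as $n\to\infty$. The fields $H$, $H_j$ and $G(U_j)$ are independent of $X_t^\sharp$. So \eqref{swap} lets us replace $\Theta((G(U_j))_j)$ by $e^{\beta H}\Theta((H_j)_j)$. Comparing regions of integration,
\[
X_t^\sharp+H=X_{t'}+\Re H_0+\Phi_2,
\]
where $\Phi_2=\Re G(\{u\geqs1,s\leqs0\})-\Re G(\{u<1,s>0\})$ is smooth. Put $\Phi=\Phi_1+\Phi_2$. Up to a deterministic factor with a positive limit, our measure is now $e^{\beta\Phi}Z_{t'}$, formed with the weight
\[
Y_{t'}=e^{\beta\Re H_0}\Theta((H_j)_j).
\]
This weight is independent of $\mc G_{t'}$, and the law of $Y_{t'}(e^{-t'}\cdot)$ does not depend on $t$. The fields $H_0,H_j$ are independent and have spectral densities, so each is an $L^2$ kernel convolved with a white noise on $\RR$. Approximating the rescaled kernels by smooth compactly supported ones and using \eqref{swap}, we may assume that the weight has finite range. Proposition \ref{gaussian prop}, applied to $\phi e^{\beta\Phi}$, now gives a limit of the form \eqref{laplace} with $e^{2\Phi}\mu'$ in place of $\mu$.

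Apply the same reductions with exponent $2$ and $\Theta\equiv1$ to the tight family in \eqref{mu}. The last claim of Proposition \ref{gaussian prop} shows that $\mu$ is a constant multiple of $e^{2\Phi}\mu'$. The constant is positive because $\mu$ is non-trivial. This proves the first assertion, and shows that $\mu$ has full support and no atoms.

For the second family take $\Theta\equiv1$. If it tended to zero, then so would the measure with the extra factor $e^{\beta H}$, by \eqref{swap}. This contradicts \eqref{lower} with $Y=e^{\beta\Re H_0}$, since $C(1)>0$.
\end{proof}

\subsection{Factorising $M_f$}\label{scales sec}

Let $c=1/100$, let $\theta,\beta_0$ be as in Section \ref{moment sec}, and let $K$ be a large integer. For large $N$ define $K_J=K$ and $K_{j-1}=K_j^{1+c}$ for $2\leqs j\leqs J$, where $J$ is maximal subject to $K_1^{1+c}\leqs L$. Put $y_j=N^{1/K_j}$, $y_0=3/2$ and $K_0=L/\log y_0$. Then for $1\leqs j\leqs J$ and fixed $\eta>0$,
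\[
K_{j-1}\leqs K_j^{1+3c},\qquad\log y_j\geqs L^{c/2},\qquad\sum_jK_j^{-\eta}\sim K^{-\eta}\quad(K\to\infty).
\]
Let $\mc D_j$ be the partition of $[0,1]$ into dyadic intervals of length in $(1/(2\log y_j),1/\log y_j]$. Define $\mc D$ in the same way with $N$ in place of $y_j$, and introduce the norm
\[
\|w\|^{\beta_0}=\sum_{I\in\mc D}\sup_I|w/a_N|^{\beta_0}.
\]
It dominates $\sup|w|/a_N$ and $(L\int_0^1|w/a_N|^\beta)^{1/\beta}$ for every $\beta\geqs\beta_0$.

Call a function $w\geqs0$ \emph{$j$-good} if
\[
\sum_{I\in\mc D_j}\sup_I(K_jw/a_N)^{2+\theta}\leqs K_j^{\theta^2}.
\]
In that case
\begin{equation}\label{good}
\|w\|^{\beta_0}\ll K_j^{1-\beta_0+2\theta^2},
\end{equation}
and \eqref{good} also holds for $j=0$ and $w=1$. With $t=\log\log y_j$ we have $a_N/K_j\asymp e^tt^{-3/4}$ and $\sum_{I\in\mc D_j}\sup_Ie^{\beta W_t}\leqs2V_t$. Apply Lemma \ref{sw lem}, and Lemma \ref{tail lem} for $X^\sharp$ with $\beta=2+\theta$ and $A=\frac14\theta^2\log K_j$. Uniformly for large $N$ we obtain
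\begin{equation}\label{all good}
\PP\big(2|F_{y_j}|\text{ is $j$-good for all }1\leqs j\leqs J\big)=1-o_{K\to\infty}(1).
\end{equation}

\begin{lem}\label{factor lem}
With $y=N^{1/K}$ we have $\|M_f-F_yR_y\|\leqs2K^{-1/4}$ with probability $1-o_{K\to\infty}(1)$, uniformly for large $N$.
\end{lem}

\begin{proof}
Condition on the primes up to $y_{j-1}$, and suppose that $|F_{y_{j-1}}|$ satisfies \eqref{good}. By Lemma \ref{split lem}, the conditional mean of $\|F_{y_{j-1}}R_{y_{j-1}}-F_{y_j}R_{y_j}\|^{\beta_0}$ is
\begin{equation}\label{step}
\ll K_{j-1}^{1-\beta_0+2\theta^2}K_{j-1}^{1+3\theta}K_j^{\theta-1}\leqs K_j^{-9/10}.
\end{equation}
So this norm exceeds $K_j^{-1/4}$ with probability $O(K_j^{-1/3})$. Sum over $j$ and use \eqref{all good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{freezing thm}]
Choose $\theta$ so that $\beta_0\leqs\beta$. Lemmas \ref{product lem} and \ref{factor lem} show that $\nu_\beta=L|M_f/a_N|^\beta dh$ is tight and freezes. It remains to prove that $C_\beta>0$. By H\"older's inequality and the tightness of all the $\nu_\beta$, it suffices to take $\beta=2.002$.

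Put $C^*=K^{2-2/\beta}C_{\beta,K}$. Apply \eqref{lower} with $\nu=(\log y)|F_y/a_y|^\beta dh$ and $Y=|R_y/x|^\beta$. By Lemma \ref{product lem}, uniformly in $K$ and $x>0$,
\[
\limsup_{N\to\infty}\PP(|R_y|>x)\ll\EE\big[1-e^{-C^*x^{-2}\mu([0,1])}\big]\ll(C^*x^{-2})^{20/21}.
\]
On the other hand, \eqref{basic} gives $\int_1^{K^2}x\,\PP(|R_y|>x)dx\gg K$ for large $K$. Hence $C^*\gg K^{17/20}$, and so $C_{\beta,K}\gg K^{-1/6}$. Now $(L\int_0^1|F_yR_y/a_N|^\beta)^{1/\beta}$ converges in law to $C_{\beta,K}^{1/2}$ times a positive variable whose law does not depend on $K$. As $K^{-1/12}$ is much larger than the error in Lemma \ref{factor lem}, $\nu_\beta$ cannot tend to zero.
\end{proof}

\section{The maximum: Proof of Theorem \ref{max thm}}

Write $m_I=\sup_I|M_f|/a_N$. By Lemmas \ref{fractional lem} and \ref{factor lem} and \eqref{all good}, $m_{[0,1]}$ is tight, and by stationarity so is $m_{[-1,2]}$. Since $\nu_4([0,1])\leqs m_{[0,1]}\nu_3([0,1])$, Theorem \ref{freezing thm} shows that $1/m_{[0,1]}$ is tight too. By \eqref{sup},
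\[
\Lambda:=1+\sup_{[0,1]}\frac{|M_f'|}{La_N}\ll1+m_{[-1,2]}+L^{-9}\int_\RR\frac{|M_f(h)|}{(1+|h|)^{10}}dh,
\]
so $\Lambda$ is also tight. For a fixed interval $I$, fixed $\epsilon>0$, $\beta>3$ and large $N$,
\[
\frac\epsilon\Lambda(m_I-\epsilon)_+^\beta\leqs\nu_\beta(I)\leqs m_I^{\beta-3}\nu_3([0,1]).
\]
Thus $\exp(-e^{-\beta V}\nu_\beta(I))\to\mathbf 1(m_I\leqs e^V)$ as $\beta\to\infty$. The convergence is uniform in $N$ as long as $\Lambda$ and $\nu_3([0,1])$ are bounded and $m_I$ stays away from $e^V$.

Let $P_N(\mathbf V)$ be the probability in Theorem \ref{max thm}. Since $\mu$ has no atoms, \eqref{laplace} applies to $\phi=\sum_je^{-\beta V_j}\mathbf 1_{I_j}$. For each $\epsilon>0$ we get, as $\beta\to\infty$,
\begin{align*}
\limsup_{N\to\infty}P_N(\mathbf V-\epsilon)-o(1)&\leqs\EE\exp\Big(-C_\beta\sum_je^{-2V_j}\mu(I_j)\Big)\\
&\leqs\liminf_{N\to\infty}P_N(\mathbf V+\epsilon)+o(1).
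\end{align*}
Let $C\in[0,\infty]$ be a limit point of $C_\beta$. The tightness of $m_{[0,1]}$ and of its reciprocal forces $0<C<\infty$. The resulting middle expression is continuous in $\mathbf V$, so letting $\epsilon\to0$ proves the theorem. \qed

\section{Coupling: Proof of Theorem \ref{coupling thm}}\label{coupling sec}

\subsection{Noisy readings}

The algorithm reads a vector $\mathbf y\in\RR^D$ by returning a random $v$, which is either a nearby vector or a failure symbol $\dagger$. We write $dv$ for Lebesgue measure plus a unit mass at $\dagger$. The next lemma is an instance of the Fourier mollification used in \cite{DKN}.

\begin{lem}\label{reading lem}
Let $D,\sigma\geqs1$ and $0<\delta<1/2$. There are probability densities $v\mapsto\kappa_v(\mathbf y)$, and polynomials $q_v(\mathbf y)\geqs\kappa_v(\mathbf y)$ of degree $O(\sigma^2D^4\delta^{-4})$, with the following properties.
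\begin{enumerate}
\item For every $\mathbf y$, the probability of returning a vector with $|v-\mathbf y|_\infty>\delta$ is at most $\delta$.
\item If $\mathbf Y$ is a random vector with $(\EE|Y_i|^k)^{1/k}\leqs\sigma\sqrt k$ for all $i$ and all $k\geqs2$, then $\EE q_\dagger(\mathbf Y)\leqs3\delta$ and $\int\EE q_v(\mathbf Y)dv\leqs1+4\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $\Omega=2D/\delta^2$ and $\Lambda=1+\sigma\sqrt{D/\delta}$. Add to each coordinate of $\mathbf y$ an independent variable with the Fej\'er density $(1-\cos\Omega x)/(\pi\Omega x^2)$. Return the result if it lies in $[-\Lambda,\Lambda]^D$, and $\dagger$ otherwise. Each added variable exceeds $\delta$ in modulus with probability at most $\delta/D$. This gives (1), and shows that we may take $q_\dagger=\delta+|\mathbf y|^2/(\Lambda-1)^2$.

Outside the cube take $q_v=0$. For $v$ in the cube, $\kappa_v$ is the Fourier transform of a measure on $[-\Omega,\Omega]^D$ of total variation at most $\Omega^D$. So it differs from its Taylor polynomial of degree $k-1$ at the origin by at most $\Omega^D(\Omega\sqrt D|\mathbf y|)^k/k!$. Let $k$ be the least even integer above $e^4\Omega^2D^2\sigma^2$, and let $q_v$ be the Taylor polynomial plus this bound. Then
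\[
0\leqs\EE[q_v(\mathbf Y)-\kappa_v(\mathbf Y)]\leqs2\Omega^D(e\Omega D\sigma/\sqrt k)^k\leqs2\Omega^De^{-k}\leqs\delta(2\Lambda)^{-D}.
\]
Integrating over the cube gives (2).
\end{proof}

\subsection{The algorithm}

Choose $\theta$ with $\beta_0\leqs\beta$, keep the notation of Section \ref{scales sec}, and write $P_j=P_{y_{j-1},y_j}$. We build step functions $w_j\geqs0$ which imitate $|F_{y_j}|$ where that is large. Start with $w_0=1$. For $1\leqs j\leqs J$, stage $j$ is as follows.
\begin{enumerate}
\item Cut each interval of $\mc D_j$ in the support of $w_{j-1}$ into $\lceil K_j^c\rceil$ equal pieces. Read the vector of values of $\Re P_j$ at their midpoints, using Lemma \ref{reading lem} with $\delta=K_j^{-c}$ and $\sigma\asymp\log K_j$ as given by \eqref{basic}.
\item On each piece, multiply $w_{j-1}$ by the exponential of the reading. Call the result $\widetilde w_j$, extended by zero. Stop if the reading was $\dagger$ or if $\widetilde w_j$ is not $j$-good.
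\item Obtain $w_j$ from $\widetilde w_j$ by setting it to zero on each $I\in\mc D_j$ with $\sup_IK_j\widetilde w_j/a_N<K_j^{-c}$.
\end{enumerate}
The support of $w_j$ consists of at most $K_j^{3c}$ intervals of $\mc D_j$. Hence the support of $w_{j-1}$ contains at most $K_j^{7c}$ intervals of $\mc D_j$, and this is also true for $j=1$. So the vector read at stage $j$ has dimension at most $K_j^{9c}$, and its polynomials $q_v$ have degree at most $K_j^{1/2}$.

There is one further stage, $J+1$, which depends on two parameters $m$ and $\rho<K^{-c}$ that are fixed as $N\to\infty$. Cut the support of $w_J$ into pieces of length about $\rho/L$. At their midpoints read the real and imaginary parts of the vector $\mathbf S$ of Lemma \ref{poly lem}, with $\delta=\rho$. The dimension and degree here are bounded independently of $N$. The output is the step function
\[
\mc M=w_J\,|Q_m(\text{reading})|.
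\]

\subsection{The law of the readings}

Let $\mathbf v=(v_1,\dots,v_j)$ be the first $j$ readings, padded with a dummy symbol if the algorithm has stopped or has nothing to read. For fixed $\mathbf v$, the vector $\mathbf Y_i(g)$ read at stage $i$ is determined by $v_1,\dots,v_{i-1}$ and consists of polynomials in the primes of the $i$th block only. Given $g$, the density of $\mathbf v$ is $\prod_{i\leqs j}\kappa_{v_i}(\mathbf Y_i(g))$. This is at most $\prod_{i\leqs j}q_{v_i}(\mathbf Y_i(g))$, which is a non-negative polynomial. For $j\leqs J$ its length is at most $N^{4\sum K_i^{-1/2}}\leqs N$, and for $j=J+1$ it is $N^{O(1)}$. Put
\[
\pi_j(\mathbf v)=(1+1/N)\prod_{i\leqs j}\EE q_{v_i}(\mathbf Y_i(f)).
\]
The blocks are independent under $f$. So \eqref{domination} gives, for every polynomial $Q\geqs0$ of length $N^{10}$ in the primes not yet read,
\begin{equation}\label{key}
\EE\Big[Q(g)\prod_{i\leqs j}\kappa_{v_i}(\mathbf Y_i(g))\Big]\leqs\pi_j(\mathbf v)\,\EE Q(f).
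\end{equation}
Integrating over $v_j,v_{j-1},\dots,v_1$ in turn, Lemma \ref{reading lem} shows that $\int\pi_j\,d\mathbf v\leqs1+O(K^{-c})$. We draw two conclusions.

First, take $Q=1$. The laws of the readings under $g$ and under $f$ are probability measures with densities at most $\pi_{J+1}$. \emph{Their total variation distance is therefore $O(K^{-c})$.}

Second, the law of $g$ weighted by $\pi_j(\mathbf v)^{-1}\prod_{i\leqs j}\kappa_{v_i}$ is dominated above $y_j$. So the bounds of Section \ref{moment sec} apply to $g$ with the first $j$ readings held fixed, and integrating over those readings costs a bounded factor.

\subsection{Accuracy of the output}

We show that for any admissible $g$, including $f$, the output is close to $|M_g|$.

Apply the second conclusion, with the first $j-1$ readings fixed, to the twentieth moment of $P_j$. By \eqref{basic} and \eqref{sup}, we have
\[
|P_j|+|P_j'|/\log y_j\leqs K_j^{c/2}\quad\text{on the support of }w_{j-1},
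\]
except with probability $O(K_j^{7c-10c}\log^{20}K_j)$. Lemma \ref{reading lem} controls the error in the reading and the probability of $\dagger$. So with probability $1-O(K^{-c})$, at every stage $j\leqs J$ that is reached,
\begin{equation}\label{accurate}
\widetilde w_j=\big(1+O(K_j^{-c/2})\big)w_{j-1}e^{\Re P_j}=\big(1+O(K_j^{-c/2})\big)w_{j-1}|E_{y_{j-1},y_j}|.
\end{equation}
In particular $\widetilde w_j\leqs2|F_{y_j}|$. Under $f$, \eqref{all good} now shows that the algorithm stops early with probability $o_{K\to\infty}(1)$. Stopping is determined by the readings, so the same is true under $g$.

If the algorithm completes stage $j$ and \eqref{accurate} holds, then
\begin{align*}
\big\|w_{j-1}|R_{y_{j-1}}|-w_j|R_{y_j}|\big\|\ll{}&\|w_{j-1}(R_{y_{j-1}}-E_{y_{j-1},y_j}R_{y_j})\|\\
&+K_j^{-c/2}\|\widetilde w_jR_{y_j}\|+\|(\widetilde w_j-w_j)R_{y_j}\|.
\end{align*}
We bound the mean of the $\beta_0$th power of each term, on the event that stage $j$ is completed. For the first term we fix $j-1$ readings, and Lemma \ref{split lem} gives $O(K_j^{-9/10})$ as in \eqref{step}. For the other two we fix $j$ readings and use Lemma \ref{fractional lem}. By \eqref{good} the second term contributes $O(K_j^{-c+5\theta^2})$. The discarded intervals lie below the threshold $K_j^{-c}$, and $\widetilde w_j$ is $j$-good, so
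\[
\|\widetilde w_j-w_j\|^{\beta_0}\ll K_j^{1-\beta_0}K_j^{-c\theta}K_j^{\theta^2}.
\]
Hence the third term contributes $O(K_j^{-c\theta+4\theta^2})$. Since $c\geqs10\theta$, all three bounds are $O(K_j^{-6\theta^2})$. By Markov's inequality each term is at most $K_j^{-\theta^2}$, except with probability $O(K_j^{-\theta^2})$. Summing over $j$,
\[
\big\||M_g|-w_J|R_{y_J}|\big\|\ll K^{-\theta^2}
\]
with probability $1-o_{K\to\infty}(1)$.

Now fix $K$, so that $\|w_J\|$ is bounded and the support of $w_J$ contains boundedly many intervals of $\mc D$. By \eqref{key}, \eqref{sup} and Lemma \ref{poly lem} with $k=4$, the norm $\|w_J(R_{y_J}-Q_m(\mathbf S))\|$ is small in probability once $m$ is large. Fix such an $m$. By \eqref{key} and \eqref{sup} again, $|\mathbf S|+|\mathbf S'|/L$ is bounded in probability on the support of $w_J$. So $\|w_J|Q_m(\mathbf S)|-\mc M\|$ is small in probability once $\rho$ is small.

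Given $\epsilon>0$, we can therefore choose $K$, then $m$, then $\rho$, so that for large $N$
\[
\PP\big(\text{the algorithm finishes and }\||M_g|-\mc M\|\leqs\epsilon\big)\geqs1-\epsilon,
\]
the same holds for $f$, and the two laws of the readings are within $\epsilon$ in total variation. Couple the readings so that they agree with probability at least $1-\epsilon$, and then sample $g$ and $f$ from their conditional laws. With probability at least $1-3\epsilon$ we have $\||M_g|-|M_f|\|\leqs2\epsilon$. Letting $\epsilon\to0$ slowly with $N$ proves Theorem \ref{coupling thm}. \qed

\end{document}
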